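\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\def\R{{\mathbb R}}
\def\E{{\mathbb E}}
\def\vp{\varepsilon}
\newcommand{\NN}{\mathcal N}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}

\begin{document}
\title[Sampling and Lipschitz spaces]{Sampling and the approximation property for spaces of Lipschitz functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a Banach space $X$, we ask whether the space $\Lip_0(X)$ of Lipschitz functions on $X$ has the approximation property. The answer is known to be negative when $X^*$ fails this property, and the question has been open for the Hilbert space $X=\ell_2$. We prove that $\Lip_0(X)$ fails the approximation property for every infinite dimensional Banach space $X$. The same holds for $\Lip_0(M)$ whenever $M\subseteq X$ has nonempty interior. In particular, the Lipschitz-free space over an infinite dimensional Banach space never has the uniform approximation property. The proof iterates a construction in which each possible sample is assigned a function that detects it.
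\end{abstract}

\thanks{2020 \textit{Mathematics Subject Classification}: 46B28, 46E15, 46B20, 46B09}
\maketitle

\section{Introduction}

A basic way to study a space of functions is to replace each function by finitely many linear measurements and then approximately rebuild it. A Banach space $Y$ has the {\em approximation property} if this can be done uniformly on compact sets. That is, for every compact $K\subseteq Y$ and $\vp>0$ there is a finite rank operator $T:Y\to Y$ with
\begin{equation}\label{E:AP}
\|Ty-y\|\leq\vp\hspace{1cm}\textrm{ for all }y\in K.
\end{equation}
The first space without this property was built by Enflo \cite{E73}. Examples among the classical spaces have been much harder to find. The best known one is $B(\ell_2)$, due to Szankowski \cite{S81}, and we refer to \cite{dlS22} for a discussion.

We study \eqref{E:AP} for Lipschitz functions. If $M$ is a metric space with a base point, then $\Lip_0(M)$ is the space of real Lipschitz functions on $M$ which vanish at that point, normed by the Lipschitz constant $\Lip(f)$. It is the dual of the Lipschitz-free space $\mathcal F(M)$. Godefroy and Kalton proved that $\mathcal F(X)$ has the bounded approximation property exactly when the Banach space $X$ does \cite{GK03}. Much less is known about $\Lip_0(X)$. Lindenstrauss proved that $X^*$ is complemented in $\Lip_0(X)$ \cite{L64}, so that $\Lip_0(X)$ fails the approximation property whenever $X^*$ fails it. This says nothing about Hilbert space, and it has been an open problem whether $\Lip_0(\ell_2)$ has the approximation property; see \cite{G15} and \cite{HR22}. A natural approach is to project onto the quadratic forms and then apply Szankowski's theorem. However, H\'ajek and Russo showed that the quadratic forms are not complemented in the Lipschitz functions on the unit ball of any infinite dimensional space with nontrivial type \cite{HR22}.

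We solve the problem by proving that {\em $\Lip_0(X)$ fails the approximation property for every infinite dimensional Banach space $X$}. To our knowledge this was not known for any $\ell_p$ with $1<p<\infty$. Our proof does not apply when $X$ is finite dimensional.

Our construction resembles one of Freeman and Ghoreishi \cite[Theorem 2.1]{FG21}. To show that the $L_1$ norm on a subspace can be hard to discretize, they index basis vectors by all the ways of choosing $n$ sampling locations, and they give each vector a bump at each of its locations. Such a vector is almost invisible on average, and yet it is large on its own sample. Our construction uses bumps with random signs and is iterated, so that the samples at one stage become the points which are sampled at the next. No theorem from \cite{FG21} is needed. The use of a telescoping series of traces comes from Enflo \cite{E73} and Davie \cite{D73}. Prescribing gradients on nested thin layers is the method of laminates, as in \cite{CFM05}.

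In Section \ref{S:samples} we carry out the iteration on finite trees whose nodes are labeled by linear functionals. In Section \ref{S:functionals} we show that an average over points can be rewritten as an average over signed samples. In Section \ref{S:Lip} we realize the labels as gradients of Lipschitz functions, with a constant that does not depend on the tree. These three pieces are combined in Section \ref{S:AP}.

\section{Constructing sections from iterated samples}\label{S:samples}

Throughout, $X$ is an infinite dimensional real Banach space. By Mazur's theorem there are unit vectors $(e_j)_{j\geq-1}$ in $X$ with biorthogonal functionals $(e_j^*)_{j\geq-1}$ in $X^*$ such that $\|e_j^*\|\leq4$. The vector $e_{-1}$ is not used until Section \ref{S:Lip}. Let $F_L=\spn(e_j)_{j=0}^L$ and identify $F_L^*$ with $\spn(e_j^*)_{j=0}^L\subseteq X^*$. On both spaces, $|\cdot|_1$ and $|\cdot|_\infty$ denote the $\ell_1$ and $\ell_\infty$ norms of the coordinates. Thus $\|v\|\leq|v|_1$ for $v\in F_L$, and $\|a\|\leq4|a|_1$ for $a\in F_L^*$.

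For $i\geq1$ let $T_i=T_{i-1}^{24}$ and $\gamma_i=2T_i^{-1/12}$. We take the integer $T_0\geq288$ so large that for all $i\geq1$,
\begin{equation}\label{E:const}
\begin{gathered}
i\gamma_i\leq1,\qquad 10\,T_i\exp\big(T_i^{1/12}-\tfrac12T_i^{1/6}\big)\leq2^{-i-1},\\
\prod_{k=1}^\infty(1+2\gamma_k)\leq2,\qquad 144\sum_{k=1}^\infty T_k^{-1/4}<\frac12 .
\end{gathered}
\end{equation}
We define the sets of {\em samples} by
$$\Omega_0=\{1,\dots,T_1^3\}\qquad\textrm{and}\qquad\Omega_i=\big(\Omega_{i-1}\times\{-1,1\}\big)^{T_i}.$$
Each has the uniform probability measure, and we write $\E_i$ for the average over $\omega\in\Omega_i$. For $i\geq1$ a sample is written as $\omega=(\omega_1,\vp_1,\dots,\omega_{T_i},\vp_{T_i})$, and
$$h_t=(\omega_1,\vp_1,\dots,\omega_{t-1},\vp_{t-1})$$
is its history before time $t$. Induction gives $\log|\Omega_i|\leq T_i^2=T_{i+1}^{1/12}$ for all $i\geq0$.

We call the elements of $\Omega_0$ {\em letters}. When fully written out, $\omega\in\Omega_L$ is a word made of signs and of $P_L=T_1\cdots T_L$ letters. The {\em nodes} of $\omega$ are its initial segments which end in a letter, and $\bar\omega$ is the longest one. Let $\NN_L$ be the set of all nodes of all samples in $\Omega_L$. A node consisting of one letter is called {\em initial}. Any other node $s$ has a parent $s^-$, obtained by cutting $s$ back to the previous letter. For $L\geq1$, each $s\in\NN_L$ has a unique form $s=(h_t,s')$ with $1\leq t\leq T_L$ and $s'\in\NN_{L-1}$.

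A {\em field} of level $L$ is a map $\xi:\NN_L\to F_L^*$. We put
$$\|\xi\|=\max_s|\xi(s)|_1\qquad\textrm{and}\qquad|\xi|_\infty=\max_s|\xi(s)|_\infty.$$
We say that $\xi$ {\em meets} $\sigma\in\Omega_L$ if $\xi(s)\neq0$ for some node $s$ of $\sigma$. Below we define subspaces $W_s^L\subseteq F_L$ for $s\in\NN_L$, with $W_s^L=\{0\}$ when $s$ is initial. A field is a {\em $\delta$-section} if for every node $s$ which is not initial,
\begin{equation}\label{E:section}
|\xi(s)(w)-\xi(s^-)(w)|\leq\delta|w|_1\hspace{1cm}\textrm{ for all }w\in W_s^L.
\end{equation}
A $0$-section is called a {\em section}, and $U_L$ is the space of sections of level $L$.

The following lemma holds for any choice of the subspaces $W_s^L$. It splits the function attached to a sample into a small part and a part which is rarely seen.

\begin{lem}\label{L:split}
Let $L\geq0$, $i\geq1$, and let $(\psi_\omega)_{\omega\in\Omega_{i-1}}\subseteq U_L$ satisfy $\|\psi_\omega\|\leq C$. There are $g_\omega,\varphi_\omega\in U_L$ for $\omega\in\Omega_i$ such that the following holds.
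\begin{enumerate}
\item $T_i^{-1/3}\sum_{t=1}^{T_i}\vp_t\psi_{\omega_t}=g_\omega+\varphi_\omega$.
\item $\|g_\omega\|\leq72\,T_i^{-1/3}C$ and $\|\varphi_\omega\|\leq T_i^{2/3}C$.
\item If $\sigma\in\Omega_L$ is met by a proportion at most $T_i^{-2}$ of the sections $\psi_\omega$, then it is met by a proportion at most $T_{i+1}^{-3}$ of the sections $\varphi_\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\omega\in\Omega_i$. For $s\in\NN_L$, let $I(s)$ be the set of $t$ such that $\psi_{\omega_t}$ is nonzero at $s$ or at an ancestor of $s$. Order $I(s)$ by the first node at which this happens, and break ties by the value of $t$. Let $I_0(s)$ consist of the first $72$ elements of $I(s)$, or of all of them if there are fewer. We let
$$g_\omega(s)=T_i^{-1/3}\sum_{t\in I_0(s)}\vp_t\psi_{\omega_t}(s),\qquad \varphi_\omega(s)=T_i^{-1/3}\sum_{t\notin I_0(s)}\vp_t\psi_{\omega_t}(s).$$
This gives (1) and (2). If $s$ is not initial, then $I_0(s^-)\subseteq I_0(s)$, and $\psi_{\omega_t}(s^-)=0$ for all $t\in I_0(s)\setminus I_0(s^-)$. Hence
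$$g_\omega(s)-g_\omega(s^-)=T_i^{-1/3}\sum_{t\in I_0(s)}\vp_t\big(\psi_{\omega_t}(s)-\psi_{\omega_t}(s^-)\big),$$
which vanishes on $W^L_s$. Thus $g_\omega$ is a section, and so is $\varphi_\omega$ by (1).

If $\varphi_\omega$ meets $\sigma$, then at least $72$ of the sections $\psi_{\omega_1},\dots,\psi_{\omega_{T_i}}$ meet $\sigma$. As the $\omega_t$ are independent, this has probability at most
$$\binom{T_i}{72}T_i^{-144}\leq T_i^{-72}=T_{i+1}^{-3}.$$
This proves (3).
\end{proof}

We now give the construction. At stage $L$ we define the subspaces $W_s^L$, vectors $v(\omega)\in F_L$ with $|v(\omega)|_\infty=1$ for $\omega\in\Omega_L$, and sections $\varphi_\omega^L,g_\omega^L\in U_L$ for $\omega\in\Omega_0\cup\dots\cup\Omega_L$. For a field $\xi$ of level $L$ and $\omega\in\Omega_L$, we write
$$\xi[\omega]=\xi(\bar\omega)\big(v(\omega)\big).$$

At stage $0$ every node is initial. For $\omega\in\Omega_0$ we let $v(\omega)=e_0$ and $g^0_\omega=0$. We let $\varphi^0_\omega(s)=e_0^*$ if $s=\omega$, and $\varphi_\omega^0(s)=0$ otherwise.

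Suppose that $L\geq1$ and that stage $L-1$ is complete. Write $T=T_L$. Let $\mathcal A$ be the family consisting of the following functions of $\sigma\in\Omega_{L-1}$:
\begin{itemize}
\item $e_j^*(v(\sigma))$, for $0\leq j\leq L-1$;
\item $\xi[\sigma]/\|\xi\|$, for each nonzero $\xi$ among the sections $\varphi^{L-1}_\omega$ and $g_\omega^{L-1}$ with $\omega\in\Omega_0\cup\dots\cup\Omega_{L-1}$.
\end{itemize}
These functions take values in $[-1,1]$, and $|\mathcal A|\leq5|\Omega_{L-1}|$. For $\omega\in\Omega_L$ and $1\leq t\leq T$, put $\theta_t=1$ if
$$\Big|\sum_{r\leq q}\vp_r\alpha(\omega_r)\Big|\leq T^{7/12}\hspace{1cm}\textrm{ for all }q<t\textrm{ and all }\alpha\in\mathcal A,$$
and put $\theta_t=0$ otherwise. Then $\theta_t$ depends only on $h_t$ and is nonincreasing in $t$. The stopped sums have absolute value at most $T^{7/12}+1$, and hence
\begin{equation}\label{E:stop}
T^{-2/3}\Big|\sum_{r\leq t}\theta_r\vp_r\alpha(\omega_r)\Big|\leq\gamma_L\hspace{1cm}\textrm{ for all }t\leq T\textrm{ and }\alpha\in\mathcal A.
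\end{equation}
For $\omega\in\Omega_L$ and $s=(h_t,s')\in\NN_L$ we let
\begin{equation}\label{E:vw}
v(\omega)=e_L+T^{-2/3}\sum_{r\leq T}\theta_r\vp_rv(\omega_r),\qquad w_L(s)=e_L+T^{-2/3}\sum_{r<t}\theta_r\vp_rv(\omega_r).
\end{equation}
By \eqref{E:stop}, both vectors are within $\gamma_L$ of $e_L$ in the norm $|\cdot|_\infty$. In particular $|v(\omega)|_\infty=1$. If $s$ is not initial, we let
$$W_s^L=W_{s'}^{L-1}+\R\,w_L(s).$$

Next we extend each $\xi\in U_{L-1}$ to a field $\xi^+$ of level $L$. For $s=(h_t,s')$, the functional $\xi^+(s)$ is determined by
\begin{equation}\label{E:ext}
\xi^+(s)|_{F_{L-1}}=\xi(s')\qquad\textrm{and}\qquad\xi^+(s)\big(w_L(s)\big)=T^{-2/3}\sum_{r<t}\theta_r\vp_r\xi[\omega_r].
\end{equation}
The map $\xi\mapsto\xi^+$ is linear, and we claim that $\xi^+\in U_L$. If $s'$ is not initial, then $s^-=(h_t,(s')^-)$ and $w_L(s^-)=w_L(s)$, so \eqref{E:section} with $\delta=0$ follows from \eqref{E:ext}. If $s'$ is initial and $t>1$, then $s^-=(h_{t-1},\bar\omega_{t-1})$ and $W_s^L=\R\,w_L(s)$. In this case
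$$w_L(s)=w_L(s^-)+T^{-2/3}\theta_{t-1}\vp_{t-1}v(\omega_{t-1}),$$
and so $\xi^+(s^-)(w_L(s))=\xi^+(s)(w_L(s))$. This proves the claim.

For $\omega\in\Omega_0\cup\dots\cup\Omega_{L-1}$ we let $\varphi^L_\omega=(\varphi^{L-1}_\omega)^+$ and $g^L_\omega=(g^{L-1}_\omega)^+$. For $\omega\in\Omega_L$ we obtain $g_\omega^L$ and $\varphi_\omega^L$ by applying Lemma \ref{L:split} to the family $(\varphi^L_\omega)_{\omega\in\Omega_{L-1}}$. This completes stage $L$.

It remains to define $g^L_\omega$ and $\varphi^L_\omega$ for $\omega\in\Omega_i$ with $i>L$. We do so by induction on $i$, applying Lemma \ref{L:split} to the family $(\varphi^L_\omega)_{\omega\in\Omega_{i-1}}$ in $U_L$. These last sections play no role in the later stages. The next theorem collects the properties that we need.

\begin{thm}\label{T:sections}
The following holds for all $L\geq0$, $i\geq0$ and $\omega\in\Omega_i$.
\begin{enumerate}
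\item $|v(\omega)|_1\leq2$. If $L\geq1$, then $|w_L(s)|_1\leq2$ for all $s\in\NN_L$, and $\E_L\theta_t\geq1-2^{-L-1}$ for all $t\leq T_L$.
\item $\|\varphi_\omega^L\|\leq2T_i$ and $\|g_\omega^L\|\leq T_i^{-1/4}$.
\item If $i\geq1$, then $T_i^{-1/3}\sum_{t=1}^{T_i}\vp_t\varphi^L_{\omega_t}=g_\omega^L+\varphi_\omega^L$.
\item If $i\geq L$, then each $\sigma\in\Omega_L$ is met by a proportion at most $T_{i+1}^{-3}$ of the sections $(\varphi^L_\omega)_{\omega\in\Omega_i}$.
\end{enumerate}
\end{thm}

\begin{proof}
By \eqref{E:stop}, the vectors in \eqref{E:vw} have $\ell_1$ norm at most $1+L\gamma_L\leq2$. Write $T=T_L$. Hoeffding's inequality, a union bound over $q$ and $\alpha$, and \eqref{E:const} show that $\theta_t=0$ has probability at most
$$2T|\mathcal A|\exp\big(-\tfrac12T^{1/6}\big)\leq10\,T\exp\big(T^{1/12}-\tfrac12T^{1/6}\big)\leq2^{-L-1}.$$
This proves (1).

Let $\xi$ be one of the sections used to define $\mathcal A$ at stage $L$. For $s=(h_t,s')$, we have by \eqref{E:stop} and \eqref{E:ext} that
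$$|\xi^+(s)(e_L)|\leq\big|\xi^+(s)(w_L(s))\big|+\big|\xi(s')(w_L(s)-e_L)\big|\leq2\gamma_L\|\xi\|.$$
Thus $\|\xi^+\|\leq(1+2\gamma_L)\|\xi\|$. It follows from \eqref{E:const} that for $\omega\in\Omega_i$ and $L>i$,
\begin{equation}\label{E:twice}
\|\varphi_\omega^L\|\leq2\|\varphi_\omega^i\|\qquad\textrm{and}\qquad\|g^L_\omega\|\leq2\|g_\omega^i\|.
\end{equation}
This gives (2) for $i=0$. Suppose that (2) holds for $i-1$, and let $\omega\in\Omega_i$. For $L\leq i$, Lemma \ref{L:split} with $C=2T_{i-1}=2T_i^{1/24}$ gives
$$\|\varphi_\omega^L\|\leq2T_i^{17/24}\leq T_i\qquad\textrm{and}\qquad\|g_\omega^L\|\leq\frac{144}{T_{i-1}}T_i^{-1/4}\leq\frac12T_i^{-1/4}.$$
The case $L>i$ follows from \eqref{E:twice}, and (2) is proved.

For $L\leq i$, statement (3) is part of Lemma \ref{L:split}. For $L>i$ it follows from the linearity of $\xi\mapsto\xi^+$.

We prove (4) by induction on $i$. The case $i=0$ holds because $|\Omega_0|=T_1^3$. Let $i\geq1$. If $L<i$, the induction hypothesis allows us to apply Lemma \ref{L:split}(3) directly. Now let $L=i$ and $\sigma\in\Omega_i$. By \eqref{E:ext}, a section $\xi^+$ can meet $\sigma$ only if $\xi$ meets one of $\sigma_1,\dots,\sigma_{T_i}$. Hence $\sigma$ is met by a proportion at most $T_i\cdot T_i^{-3}$ of the sections $(\varphi_\omega^i)_{\omega\in\Omega_{i-1}}$, and Lemma \ref{L:split}(3) applies again.
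\end{proof}

\section{Constructing functionals which average over samples}\label{S:functionals}

In Section \ref{S:samples} we attached to each sample the signed sum of the functions at its points. We now show that functionals satisfy the dual relation. This is where condition \eqref{E:section} is used.

If $L\geq1$, $\xi$ is a field of level $L$, and $h_t$ is a history, let $\xi_{h_t}$ be the field of level $L-1$ given by $\xi_{h_t}(s')=\xi(h_t,s')|_{F_{L-1}}$. If $\xi$ is a $\delta$-section then so is $\xi_{h_t}$. For $\sigma\in\Omega_i$ and $L\geq i$, we define a linear functional $D_\sigma^L$ on the fields of level $L$ by
\begin{equation}\label{E:D}
D^i_\sigma\xi=\xi[\sigma],\qquad D^L_\sigma\xi=\frac1{T_L}\sum_{t=1}^{T_L}\E_L\big(\theta_t\,D_\sigma^{L-1}\xi_{h_t}\big)\quad\textrm{ for }L>i.
\end{equation}
In the second formula $\sigma$ is fixed and the average is over the history $h_t$.

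\begin{prop}\label{P:D}
Let $0\leq i\leq L$ and let $\xi$ be a field of level $L$.
\begin{enumerate}
\item $|D_\sigma^L\xi|\leq2|\xi|_\infty$ for all $\sigma\in\Omega_i$.
\item $D^L_\sigma\varphi_\sigma^L\geq1/2$ for all $\sigma\in\Omega_0$.
\item If $i\geq1$, $\xi$ is a $\delta$-section, and $\psi:\Omega_{i-1}\to[-1,1]$, then
$$\bigg|\E_{i-1}\big(\psi(\omega)D_\omega^L\xi\big)-\E_i\Big(T_i^{-1/3}\sum_{t=1}^{T_i}\vp_t\psi(\omega_t)\,D_\omega^L\xi\Big)\bigg|\leq2T_iP_i\,\delta.$$
\end{enumerate}
\end{prop}

\begin{proof}
Statement (1) follows from $|v(\sigma)|_1\leq2$. For (2), note that $D^0_\sigma\varphi^0_\sigma=1$ and that $(\varphi_\sigma^L)_{h_t}=\varphi_\sigma^{L-1}$. Theorem \ref{T:sections}(1) now gives
$$D_\sigma^L\varphi_\sigma^L\geq\prod_{k=1}^L(1-2^{-k-1})\geq\frac12.$$

For $L>i$, the expression inside the absolute value in (3) is an average of the same expressions for the fields $\xi_{h_t}$, multiplied by $\theta_t$. It therefore suffices to prove (3) for $L=i$. Write $T=T_i$, and for $\omega\in\Omega_i$ put $x_t=\xi_{h_t}[\omega_t]$. By \eqref{E:D},
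\begin{equation}\label{E:left}
\E_{i-1}\big(\psi(\omega)D_\omega^i\xi\big)=\frac1T\sum_{t=1}^T\E_i\big(\theta_t\psi(\omega_t)x_t\big).
\end{equation}

Let $s_1,\dots,s_{P_i}$ be the nodes of $\omega\in\Omega_i$ in order. Put $u_k=w_i(s_k)$ for $k\leq P_i$, and put $u_{P_i+1}=v(\omega)$. Then $u_1=e_i$. If $s_k=(h_t,\bar\omega_t)$ for some $t$, then
$$u_{k+1}-u_k=T^{-2/3}\theta_t\vp_tv(\omega_t),$$
and otherwise $u_{k+1}=u_k$. For $2\leq k\leq P_i$ we have $u_k\in W^i_{s_k}$ and $|u_k|_1\leq2$, so that
$$|\xi(s_k)(u_k)-\xi(s_{k-1})(u_k)|\leq2\delta.$$
Summing along the nodes of $\omega$ gives
\begin{equation}\label{E:tele}
\xi[\omega]=\xi(s_1)(e_i)+T^{-2/3}\sum_{r=1}^T\theta_r\vp_rx_r+R(\omega),\qquad|R(\omega)|\leq2P_i\delta.
\end{equation}
The first term on the right depends only on $\omega_1$, and $\theta_rx_r$ depends only on $h_r$ and $\omega_r$. We multiply \eqref{E:tele} by $\vp_t\psi(\omega_t)$ and average. The first term and the terms with $r<t$ vanish on averaging over $\vp_t$. The terms with $r>t$ vanish on averaging over $\vp_r$. Thus
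$$\Big|\E_i\big(\vp_t\psi(\omega_t)\xi[\omega]\big)-T^{-2/3}\,\E_i\big(\theta_t\psi(\omega_t)x_t\big)\Big|\leq2P_i\delta.$$
Multiplying by $T^{-1/3}$, summing over $t$, and comparing with \eqref{E:left} proves (3).
\end{proof}

\section{Constructing Lipschitz functions}\label{S:Lip}

We now realize sections as gradients. A function can change its gradient from $\xi(s^-)$ to $\xi(s)$ on a thin tube around a translate of $W^L_s$, because the two functionals agree on $W^L_s$. In the other direction, the average of a derivative along $W^L_s$ hardly changes when a measure is concentrated on many such tubes.

\begin{prop}\label{P:Lip}
Let $L\geq0$, $\delta>0$, and let $B\subseteq X$ be an open ball. There is a linear map $J$ from $U_L$ to the Lipschitz functions on $X$, and a linear map $Q$ from the Lipschitz functions on $X$ to the fields of level $L$, such that the following holds for all $\xi\in U_L$ and all Lipschitz $f$.
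\begin{enumerate}
\item $J\xi$ vanishes outside $B$, and $\Lip(J\xi)\leq36\|\xi\|$.
\item $Qf$ depends only on $f|_B$, and $|Qf|_\infty\leq\Lip(f)$.
\item $Qf$ is a $\delta\Lip(f)$-section.
\item $|QJ\xi-\xi|_\infty\leq\delta\|\xi\|$.
\end{enumerate}
\end{prop}

\begin{proof}
After a translation we may assume that $B$ is centered at $0$. Let $F=F_L+\R e_{-1}$ and write $W_s=W_s^L$. We add a root $\varnothing$ which is the parent of the initial nodes, and we set $\xi(\varnothing)=0$ for all $\xi\in U_L$.

We will choose an open set $O_s\subseteq X$ for each node, together with a smooth probability density $\rho_s$ on $F$ whose support is a compact subset of $O_s$. The map $Q$ is then defined by
\begin{equation}\label{E:Q}
Qf(s)(w)=\int_F(\partial_wf)\,\rho_s=-\int_Ff\,\partial_w\rho_s\hspace{1cm}\textrm{ for }w\in F_L.
\end{equation}
Let $O_\varnothing=B$, and let $\rho_\varnothing$ be any such density.

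Suppose that $O_q$ and $\rho=\rho_q$ have been chosen. We treat all children $s$ of $q$ at once. Let $S$ be the support of $\rho$ and let $d=\dist(S,X\setminus O_q)>0$. Choose a $3/d$-Lipschitz function $\chi:X\to[0,1]$ which equals $1$ where $\dist(x,S)\leq d/3$ and equals $0$ where $\dist(x,S)\geq2d/3$.

For each child $s$, write $F=W_s\oplus G_s$, and normalize the Lebesgue measures so that Fubini's theorem holds. Integration over $W_s=\{0\}$ means evaluation at $0$. Consider the functions of $z\in G_s$ given by
$$\int_{W_s}\rho(z+y)\,dy\qquad\textrm{and}\qquad\int_{W_s}f(z+y)\,\partial_w\rho(z+y)\,dy,$$
where $\Lip(f)\leq1$, $w\in W_s$ and $|w|_1\leq1$. The second integral does not change if a constant is added to $f$. Hence these functions are uniformly bounded, equicontinuous, and supported in one compact set, and Riemann sums approximate their integrals uniformly. We obtain a finite set $Z_s\subseteq G_s$ and weights $c_z>0$ such that
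$$\nu_s(A)=\sum_{z\in Z_s}c_z\int_{W_s}\mathbf 1_A(z+y)\,\rho(z+y)\,dy$$
is a probability measure and, for all $f$ and $w$ as above,
\begin{equation}\label{E:Riemann}
\Big|\sum_{z\in Z_s}c_z\int_{W_s}f(z+y)\,\partial_w\rho(z+y)\,dy-\int_Ff\,\partial_w\rho\Big|\leq\frac\delta2.
\end{equation}
The functional $e_{-1}^*$ vanishes on $W_s$, and it does not vanish on $G_s$. Each point of a Riemann sum may be taken anywhere in its cell. We can therefore arrange that $e_{-1}^*$ takes distinct values at all the points chosen for all the children of $q$. The flats $z+W_s$ then lie in distinct parallel hyperplanes of $X$.

Choose $0<r\leq d/6$ so small that the following three conditions hold.
\begin{itemize}
\item[(a)] The tubes $\{x\in X:\dist(x,z+W_s)\leq2r\}$, where $s$ is a child of $q$ and $z\in Z_s$, are pairwise disjoint.
\item[(b)] $r\sum_{z\in Z_s}c_z\int_{W_s}|\partial_w\rho(z+y)|\,dy\leq\delta/2$ for each child $s$ and each $w\in W_s$ with $|w|_1\leq1$.
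\item[(c)] $16r\|\partial_{e_j}\rho_p\|_{L_1(F)}\leq\delta/|\NN_L|$ whenever $0\leq j\leq L$ and $p$ is $q$ or an ancestor of $q$.
\end{itemize}
We let
\begin{align*}
O_s&=\{x\in X:\dist(x,S)<d/3\textrm{ and }\dist(x,Z_s+W_s)<r\},\\
K_s&=\{x\in X:\dist(x,S)\leq2d/3\textrm{ and }\dist(x,Z_s+W_s)\leq2r\}.
\end{align*}
Then $O_s\subseteq K_s\subseteq O_q$, and the closed sets $K_s$ are disjoint for distinct children of $q$. Let $\rho_s=\nu_s*\kappa$, where $\kappa$ is a smooth probability density on $F$ with compact support in $\{\|x\|<r\}$. The support of $\rho_s$ lies in $O_s$. This completes the recursive step.

Statement (2) is immediate from \eqref{E:Q}. For $w\in W_s$, the function $\partial_w\rho_s$ is the convolution of $\kappa$ with the signed measure which appears in the sum in \eqref{E:Riemann}. If $\Lip(f)\leq1$ and $|w|_1\leq1$, then (b) shows that the convolution changes the integral of $f$ by at most $\delta/2$. Together with \eqref{E:Riemann}, this proves (3).

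We now define $J$. Let $\vartheta:[0,\infty)\to[0,1]$ be $1$-Lipschitz, with $\vartheta=1$ on $[0,1]$ and $\vartheta=0$ on $[2,\infty)$. For a child $s$ of $q$ and for $a\in X^*$ which vanishes on $W_s$, we let
$$u_{s,a}(x)=\chi(x)\sum_{z\in Z_s}\vartheta\big(r^{-1}\dist(x,z+W_s)\big)\,a(x-z).$$
This function is linear in $a$ and is supported in $K_s$. On $O_s$ it is locally affine with derivative $a$. Since $|a(x-z)|\leq\|a\|\dist(x,z+W_s)$, each summand is bounded by $2r\|a\|$ and is $3\|a\|$-Lipschitz. The summands have disjoint closed supports, and a function which is $C$-Lipschitz near every point of $X$ is $C$-Lipschitz. Hence
\begin{equation}\label{E:u}
\sup_x|u_{s,a}(x)|\leq2r\|a\|\qquad\textrm{and}\qquad\Lip(u_{s,a})\leq\Big(3+\frac{6r}d\Big)\|a\|\leq4\|a\|.
\end{equation}
For $\xi\in U_L$, the functional $a_s=\xi(s)-\xi(s^-)$ vanishes on $W_s$ and satisfies $\|a_s\|\leq8\|\xi\|$. We let
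$$J\xi=\sum_{s\in\NN_L}u_{s,a_s}.$$

The function $J\xi$ vanishes near each point outside $B$. Let $x\in B$. The nodes $s$ with $x\in O_s$ form a chain, and we let $s$ be the last of them. On $O_s$, the terms belonging to $s$ and its ancestors add up to a locally affine function with derivative $\xi(s)$. The terms belonging to nodes which are not comparable with $s$ vanish on $O_s$. Near $x$, at most one child of $s$ contributes. The later descendants do not contribute near $x$, as their supports are closed subsets of the sets $O_p$ for the children $p$ of $s$. Thus $J\xi$ is Lipschitz near $x$ with constant $4\|\xi\|+32\|\xi\|$. This proves (1).

The same description of $J\xi$ on $O_s$ shows that for $0\leq j\leq L$,
$$QJ\xi(s)(e_j)-\xi(s)(e_j)=-\sum_p\int_Fu_{p,a_p}\,\partial_{e_j}\rho_s,$$
where $p$ runs over the proper descendants of $s$. By \eqref{E:u} and (c), each term has absolute value at most $\delta\|\xi\|/|\NN_L|$. This proves (4).
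\end{proof}

\section{Sampling and the approximation property}\label{S:AP}

The previous sections produced functions and functionals which satisfy matching identities. We turn them into a failure of the approximation property by means of Grothendieck's criterion.

\begin{thm}[{\cite[Theorem 1.e.4]{LT77}}]\label{T:Gro}
Let $Y$ be a Banach space with the approximation property. Suppose that $(y_k)\subseteq Y$ and $(y_k^*)\subseteq Y^*$ satisfy $\sum_k\|y_k^*\|\|y_k\|<\infty$ and $\sum_ky_k^*(y)y_k=0$ for all $y\in Y$. Then $\sum_ky_k^*(y_k)=0$.
\end{thm}

We can now prove the main result.

\begin{thm}\label{T:main}
Let $X$ be an infinite dimensional Banach space, and let $M\subseteq X$ have nonempty interior. Then $\Lip_0(M)$ fails the approximation property. In particular, $\Lip_0(\ell_2)$ fails the approximation property.
\end{thm}

\begin{proof}
Choose pairwise disjoint open balls $(B_L)_{L\geq1}$ in $M$ which do not contain the base point. Let $J_L$ and $Q_L$ be given by Proposition \ref{P:Lip} for the level $L$, the ball $B_L$, and $\delta=1/L$. For each $i\geq0$ and $\omega\in\Omega_i$, we define functions on $M$ by
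$$\widehat\varphi_\omega=\sum_{L=1}^\infty J_L\varphi_\omega^L\qquad\textrm{and}\qquad\widehat g_\omega=\sum_{L=1}^\infty J_Lg_\omega^L.$$
A sum of disjointly supported $C$-Lipschitz functions is $2C$-Lipschitz. By Theorem \ref{T:sections}, these functions belong to $\Lip_0(M)$, and for $\omega\in\Omega_i$ with $i\geq1$ we have
\begin{equation}\label{E:hat}
\Lip(\widehat g_\omega)\leq72\,T_i^{-1/4}\qquad\textrm{and}\qquad T_i^{-1/3}\sum_{t=1}^{T_i}\vp_t\widehat\varphi_{\omega_t}=\widehat g_\omega+\widehat\varphi_\omega.
\end{equation}

Every $f\in\Lip_0(M)$ extends to $X$ with the same Lipschitz constant. The field $Q_Lf$ does not depend on the extension, and so it is linear in $f$. Fix a free ultrafilter $\mathcal U$ on the positive integers and let
$$D_\omega(f)=\lim_{L\to\mathcal U}D_\omega^L(Q_Lf).$$
Propositions \ref{P:D}(1) and \ref{P:Lip}(2) give $\|D_\omega\|\leq2$. Propositions \ref{P:D}(2) and \ref{P:Lip}(4) give
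\begin{equation}\label{E:start}
D_\omega(\widehat\varphi_\omega)\geq\frac12\hspace{1cm}\textrm{ for all }\omega\in\Omega_0.
\end{equation}
The field $Q_Lf$ is a $(\Lip(f)/L)$-section, and the constant in Proposition \ref{P:D}(3) does not depend on $L$. Hence, for all $i\geq1$ and all $\psi:\Omega_{i-1}\to\R$,
\begin{equation}\label{E:exact}
\E_{i-1}\big(\psi(\omega)D_\omega(f)\big)=\E_i\Big(T_i^{-1/3}\sum_{t=1}^{T_i}\vp_t\psi(\omega_t)\,D_\omega(f)\Big).
\end{equation}

We define finite rank operators on $\Lip_0(M)$ by
$$A_if=\E_i\big(D_\omega(f)\,\widehat\varphi_\omega\big)\qquad\textrm{and}\qquad S_if=\E_i\big(D_\omega(f)\,\widehat g_\omega\big).$$
Applying \eqref{E:exact} to $\psi(\omega)=\widehat\varphi_\omega(x)$ for each $x\in M$, and then using \eqref{E:hat}, gives $A_{i-1}=S_i+A_i$. By \eqref{E:hat} and \eqref{E:const},
\begin{equation}\label{E:small}
\sum_{i=1}^\infty\E_i\big(\|D_\omega\|\Lip(\widehat g_\omega)\big)\leq144\sum_{i=1}^\infty T_i^{-1/4}<\frac12.
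\end{equation}
Thus for every $f\in\Lip_0(M)$,
\begin{equation}\label{E:series}
A_0f-\sum_{i=1}^\infty S_if=\lim_{i\to\infty}A_if,
\end{equation}
where the limit exists in norm and hence pointwise on $M$.

We claim that this limit is $0$. Each function $A_if$ vanishes outside the balls $B_L$. On $B_L$ it is equal to $J_L\zeta_i$, where $\zeta_i=\E_i(D_\omega(f)\varphi_\omega^L)\in U_L$. Every node in $\NN_L$ is a node of some sample. So for $i\geq L$, statements (2) and (4) of Theorem \ref{T:sections} give
$$\|\zeta_i\|\leq2\Lip(f)\cdot2T_i\cdot T_{i+1}^{-3}.$$
As this tends to $0$, we have that $A_if\to0$ pointwise on $B_L$. This proves the claim.

The left side of \eqref{E:series} is therefore an absolutely summable series of rank one operators whose sum is the zero operator. By \eqref{E:start} and \eqref{E:small}, its trace is
$$\E_0\big(D_\omega(\widehat\varphi_\omega)\big)-\sum_{i=1}^\infty\E_i\big(D_\omega(\widehat g_\omega)\big)>0.$$
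Theorem \ref{T:Gro} now shows that $\Lip_0(M)$ fails the approximation property.
\end{proof}

A Banach space $Y$ has the {\em uniform approximation property} if there are a constant $C$ and a function $k(n)$ such that each $n$-dimensional subspace of $Y$ is fixed pointwise by an operator on $Y$ of norm at most $C$ and rank at most $k(n)$. This implies the approximation property, and Heinrich proved that it passes from $Y$ to $Y^*$ \cite{H80}. Since $\mathcal F(M)^*=\Lip_0(M)$, we obtain the following.

\begin{cor}
If $M$ is a subset of an infinite dimensional Banach space and $M$ has nonempty interior, then $\mathcal F(M)$ fails the uniform approximation property.
\end{cor}

In contrast, $\mathcal F(\ell_2)$ has the metric approximation property \cite{GK03}.

Our construction uses a new direction $e_L$ at each stage. It is needed to carry the partial sums of stage $L$ while the earlier stages are being repeated. We do not know whether finitely many directions can suffice, and so the following question remains.

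\begin{prob}
Let $d\geq2$. Does $\Lip_0(\R^d)$ have the approximation property?
\end{prob}

\end{document}
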